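\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\sect}[1]{\par\bigskip\centerline{\bf #1}\nobreak\bigskip}
\newcommand{\hd}[1]{\par\medskip{\bf #1}}
\newcommand{\eop}{\ $_\blacksquare$\par\medskip}

\title[Hyperbolic disc bundles in higher dimensions]{Real and Complex Hyperbolic Structures on Disc Bundles in Higher Dimensions.\\ Every Euler Number Virtually Occurs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed arithmetic real hyperbolic manifold of even dimension $n\ge4$. We prove that an $n$-disc bundle over $N$ has a real hyperbolic finite cover if and only if its rational Pontryagin classes vanish. Every such bundle also has a complex hyperbolic finite cover, and both structures can be taken convex cocompact. In particular, the ratio $e/\chi$ of the Euler number to the Euler characteristic of the base takes all rational values. So the real and complex Gromov--Lawson--Thurston inequalities $|e|\le|\chi|$ have no analog in these dimensions, with any constant. The case $e=0$ extends the complex hyperbolic trivial bundle of Anan$'$in and Gusevskii to all even $n$.
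\end{abstract}

\maketitle

\sect{1. Introduction}

Which $n$-disc bundles over a closed hyperbolic $n$-manifold $N$ carry a complete real or complex hyperbolic metric? For $n=2$, nontrivial real examples were found by Gromov, Lawson, and Thurston, by Kuiper, and by Kapovich (see [GLT], [Kui], [Kap]). They led to the conjectural inequality $|e|\le|\chi|$ between the Euler number of the bundle and the Euler characteristic of the base [GLT]. Complex examples appear in [GKL] and [AGG]. In [AG], Anan$'$in and Gusevskii constructed a complex hyperbolic structure on a trivial bundle and asked for the same inequality in the complex case.

For $n\ge3$, every bundle over $N$ has a metric of pinched negative curvature [And], but only finitely many are hyperbolic. This is due to Belegradek [Bel1], after Kapovich had bounded $e$ in terms of $N$ (see [Kap]). The bundles with a totally geodesic section of curvature $-1$, and their deformations, have $e=0$ in the real case and $|e|=|\chi|$ in the complex case. We show that all restrictions on the Euler number disappear in finite covers.

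Call a closed connected real hyperbolic manifold {\it admissible\/} if it contains a closed immersed totally geodesic hypersurface and its fundamental group is virtually that of a compact special cube complex. Closed arithmetic manifolds of simplest type are admissible [HW2]. They exist in every dimension and include all closed arithmetic manifolds of even dimension.

\hd{1.1. Theorem.} {\sl Let $N$ be an admissible manifold of dimension $n\ge3$ and let $\xi$ be a real vector bundle of rank $n$ over $N$. The following are equivalent.

{\rm(a)} The rational Pontryagin classes of $\xi$ vanish.

{\rm(b)} Over some finite cover of $N$, the total space of $\xi$ has a complete real hyperbolic metric.

{\rm(c)} Over some finite cover of $N$, the total space of $\xi$ has a complete complex hyperbolic metric with exact K\"ahler form.

The metrics in {\rm(b)} and {\rm(c)} can be chosen convex cocompact, with compactification diffeomorphic to the closed disc bundle.}

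\hd{1.2. Corollary.} {\sl Let $N$ be admissible of even dimension $n\ge4$. For every $q\in\mathbb Q$, there are a real hyperbolic and a complex hyperbolic $n$-disc bundle over finite covers of $N$ with $e=q\chi$. For some finite cover $N'$, the trivial bundle $N'\times\mathbb R^n$ is complex hyperbolic.}

\medskip

The idea is a count. In a hyperbolic space of real dimension $2n$, we take two families of about $\ep^{-n}$ disjoint $n$-planes, spaced $\ep$ apart, so that each plane of one family crosses each plane of the other. This gives about $\ep^{-2n}$ crossings of the same sign. We join the planes by small necks into one bent plane, and then close it up to a bent finite cover of $N$. Closing up one plane costs a cover of degree $O(\ep^{1-n})$. The total degree is therefore $O(\ep^{1-2n})$, which is much less than the self-intersection number.

The two families imitate the thick links with crossing number of order $(\text{length})^{4/3}$ in [Buc] and [CKS]. The tools are bending [JM], combination in the manner of Klein and Maskit [Mas], and the linear bounds for separability in [BHP] and [HP]. The method gives no disc bundles when $n=2$ (Remark 3.6), so it says nothing about the original conjecture.

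\sect{2. The Chain and the Book}

In this section, we close up a finite chain of planes to a convex cocompact manifold. Except in Lemma 3.4 and in the proof of Theorem 1.1, $n\ge4$ is even.

\hd{2.1. Preliminaries.} We treat the two geometries together. Let $X$ be the space of negative lines in $\mathbb R^{2n,1}$ or in $\mathbb C^{n,1}$, with the metric
$$\cosh^2\dist(x,y)=\frac{|\langle x,y\rangle|^2}{\langle x,x\rangle\langle y,y\rangle}$$
of curvature $\le-1$. Let $G$ be $\mathrm{SO}_0(2n,1)$ or $\mathrm{PU}(n,1)$. In an affine chart, $\ov X$ is the closed unit ball in $\mathbb C^n=\mathbb R^{2n}$, with centre $o$. For $Y\subset X$, we write $\ov Y$ for its closure in $\ov X$ and $\partial Y:=\ov Y\setminus X$ for its ideal boundary. Put
$$P:=X\cap\mathbb R^n,\qquad W:=\{x\in P\mid x_1=0\},\qquad P^\pm:=\{x\in\ov P\mid\pm x_1\ge0\}.$$
Then $P$ is a totally geodesic real hyperbolic $n$-space preserved by $L:=\mathrm{SO}_0(n,1)\subset G$. The images of $P$ and $W$ under $G$ are called {\it planes\/} and {\it walls.} Let $Z\subset G$ be the pointwise stabilizer of $W$. It is $\mathrm{SO}(n+1)$ in the real case and the circle rotating the first coordinate in the complex case. It commutes with the stabilizer of $P^+$ in $L$.

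For a plane or a wall $Y$, let $\pi_Y:\ov X\to\ov Y$ be the nearest point projection. Over $Y$, it is a bundle of closed discs of dimension $\ge n$. We use the standard coarse geometry of $X$ [BH]. In particular, for a universal constant $\delta$ and planes or walls $Y,Y'$:

\smallskip

(A) If $\dist(\pi_Yx,\pi_Yx')\ge\delta$, the geodesic $[x,x']$ passes within $\delta$ of both projections.

(B) For $x\in X$, either $\dist(\pi_Yx,\pi_YY')\le\delta$ or $\dist(\pi_{Y'}x,\pi_{Y'}Y)\le\delta$.

\smallskip

\noindent Property (B), often called Behrstock's inequality, follows from (A) with $x':=\pi_{Y'}x$. We denote by $(x|y)$ the Gromov product at $o$. The visual metric $\varrho:=\exp(-(\cdot|\cdot))$ on $\partial X$ [Bou] is given, when $\langle o,o\rangle=-1$, by
$$\varrho(\zeta,\eta)^2=\frac{|\langle\zeta,\eta\rangle|}{2|\langle\zeta,o\rangle\langle o,\eta\rangle|}.\eqno(1)$$

Quasiconvex subgroups of hyperbolic compact special groups are separable virtual retracts [HW1]. So, after passing to a finite cover, we assume that $N=P/\Gamma$, where $\Gamma\subset L$ is the fundamental group of a compact special cube complex, and that $W$ projects to a closed embedded two-sided hypersurface $F=W/H$ with $[F]\ne0$ in $H_{n-1}(N;\mathbb Q)$. In a finite cover of $N$, every component of the preimage of $F$ is then nonseparating.

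\hd{2.1.1. Lemma {\rm(compare with [HP])}.} {\sl Let $\Gamma_*\subset\Gamma$ have finite index. Let $\Lambda\subset\Gamma_*$ preserve a nonempty closed convex set $K\subset P$ that is covered by the $\Lambda$-orbits of $v$ unit balls. Then $K/\Lambda$ embeds into $P/\Gamma'$ for some $\Lambda\subset\Gamma'\subset\Gamma_*$ of index $O(v)$. The constant depends only on $\Gamma_*$.}

\hd{Proof.} The set $A:=\{\gamma\in\Gamma_*\mid\dist(\gamma o,K)\le\diam P/\Gamma_*\}$ consists of $O(v)$ cosets $\Lambda\gamma$. After a conjugation, $1\in A$. An orbit map identifies $A$ with a set of vertices in the universal cover of the cube complex. This set is $\kappa$-quasiconvex, with $\kappa$ depending only on $\Gamma_*$.

Its combinatorial convex hull $\widehat A$ lies within a uniform distance of $A$ [Hag]. Indeed, let $x$ be a vertex of $\widehat A$ and let $a\in A$ be nearest to $x$. A hyperplane separating $x$ from $a$ also separates some $a'\in A$ from $a$. So it separates $a$ from the median of $x,a,a'$, which lies within $\kappa$ of $a$. The number of such hyperplanes is bounded.

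Thus $\widehat A/\Lambda$ has $O(v)$ vertices. It maps by a local isometry to the Salvetti complex of a right-angled Artin group containing $\Gamma_*$. The canonical completion [HW1] embeds it into a cover whose degree is its number of vertices [BHP, Lemma 2.8]. Let $\Gamma'$ be the intersection of $\Gamma_*$ with the group of this cover. If $\gamma\in\Gamma'$ and $\gamma K$ meets $K$, then $\gamma A$ meets $A$, and so $\gamma\in\Lambda$\eop

\hd{2.2. The Chain.} Put $\Gamma^+:=\{\gamma\in\Gamma\mid\gamma P^+\cap P^-=\varnothing\}$. A {\it chain\/} of length $m\ge1$ is a sequence $g_0,\dots,g_m\in G$ with
$$g_i=g_{i-1}\gamma_iz_i,\qquad\gamma_i\in\Gamma^+,\quad z_i\in Z.$$
Its planes are $Q_i:=g_iP$, oriented by $g_i$. Its walls are $W_i:=g_iW=g_{i-1}\gamma_iW\subset Q_{i-1}\cap Q_i$, $1\le i\le m$. The positive and negative sides of $W_i$ are $g_iP^\pm$ in $Q_i$ and $g_{i-1}\gamma_iP^\pm$ in $Q_{i-1}$. Throughout, terms that involve $W_0$ or $W_{m+1}$ are omitted. We speak of a {\it$(c,\ep)$-chain,} where $0<c,\ep<1$, if

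\smallskip

$\bullet$ $\varrho(\partial Q_i,\partial Q_j)\ge c\ep$ whenever $|i-j|\ge2$;

$\bullet$ the planes $Q_{i-1}$ and $Q_i$ meet along $W_i$ at an angle in $[c,\pi-c]$;

$\bullet$ $c\ep\le\diam\partial W_i\le\ep/c$.

\smallskip

The {\it slab\/} $S_i\subset Q_i$ is the intersection of the positive side of $W_i$ with the negative side of $W_{i+1}$. Glued along the walls, the slabs form an oriented copy of $P$. Its obvious map to $X$ is the {\it bent plane\/} of the chain. Two planes with disjoint ideal boundaries have at most one common point, so the bent plane of a $(c,\ep)$-chain has finitely many double points. The {\it index\/} $I$ of the chain is the sum of their local intersection numbers. In normal coordinates at a double point, each branch is a union of two linear half-spaces. Hence each local number has absolute value at most $4$.

The next statement is proved in Sections 4 and 5.

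\hd{2.2.1. Proposition.} {\sl There is $c>0$ such that, for either sign and all sufficiently small $\ep$, some $(c,\ep)$-chain has $m\le\ep^{-n}/c$ and $\pm I\ge c\ep^{-2n}$.}

\hd{2.3. Surgery.} For a torsion-free convex cocompact group $\Pi\subset G$ with domain of discontinuity $\Omega_\Pi\subset\partial X$, put $\ov M(\Pi):=(X\cup\Omega_\Pi)/\Pi$. We call this compact manifold {\it neat\/} if $\Omega_\Pi$ is nonempty, connected, and simply connected. Equivalently, the inclusion of its boundary is bijective on $\pi_0$ and $\pi_1$. For example, $\ov X$ is neat.

A {\it core\/} in $\ov M(\Pi)$ consists of a plane or a wall $Y$, a subgroup $\Lambda\subset\Pi$ preserving $Y$, and a nonempty closed convex $\Lambda$-invariant set $K\subset Y$ with $K/\Lambda$ compact. Its {\it tube\/} is the open set $T(K):=\pi_Y^{-1}(\ov Y\setminus\ov K)$. Let $K^+$ be the closed $1$-neighbourhood of $K$ in $Y$, and put $C:=K^+/\Lambda$. Finitely many cores are {\it independent\/} if all the sets $gT(K)$, $g\in\Pi/\Lambda$, for all these cores, are pairwise disjoint.

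Let $\ov M$ be a finite disjoint union of neat manifolds, each with an independent family of cores. Suppose that the $C$'s are disjointly embedded into closed manifolds $N_\alpha=Y_\alpha/\Gamma_\alpha$, $\Gamma_\alpha\subset G$. Each embedding is required to be induced by an element of $G$ that takes $Y$ onto $Y_\alpha$ and conjugates $\Lambda$ into $\Gamma_\alpha$. The {\it surgery\/} removes the sets $T(K^+)/\Lambda$ from $\ov M$. In their place, it glues the parts of the disc bundles $(\ov X\setminus\partial Y_\alpha)/\Gamma_\alpha\to N_\alpha$ that lie over the complement of the interiors of the $C$'s.

\hd{2.3.1. Lemma.} {\sl If the result of the surgery is connected, it is a neat manifold. It is homotopy equivalent to the space obtained by attaching the $N_\alpha$'s to $\ov M$ along the maps $C\to\ov M$.}

\hd{Proof.} By independence, the sets $T(K)/\Lambda$ are disjoint open subsets of $\ov M$. We glue two compact pieces along the disc bundles over the frontiers of the $C$'s, and the gluing extends to neighbourhoods by elements of $G$. So the result is a compact manifold with boundary, locally modelled on $(G,\ov X)$. Its boundary is at infinite distance. Hence its interior is complete and equals $X/\Pi'$ for some $\Pi'$. The developing map is a local homeomorphism and is injective in the interior, so it is injective. It identifies the result with an open and compact subset of $(X\cup\Omega_{\Pi'})/\Pi'$, that is, with the whole of it. Thus $\Pi'$ is convex cocompact.

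The set $Y\setminus K^+$ is equivariantly the product of the frontier of $K^+$ and a ray. So removing the tubes does not change the homotopy type of $\ov M$, and the second assertion follows. In the boundary of $\ov M$, removing the tubes amounts, up to homotopy, to removing the closed submanifolds $(\partial Y\setminus\partial K)/\Lambda$. They have codimension $\ge n\ge3$, so $\pi_0$ and $\pi_1$ do not change. In the glued disc bundles, and in the bundles along which we glue, the ideal boundary is a bundle of simply connected spheres. For both pieces and for their intersection, the inclusion of the ideal boundary is therefore bijective on $\pi_0$ and $\pi_1$. By van Kampen's theorem, the same holds for the union\eop

\hd{2.4. Closing up the Walls.} Fix a $(c,\ep)$-chain and put $R:=\log(1/\ep)$. In Subsections 2.4 and 2.5, constants depend only on $X$, $\Gamma$, and $c$. In particular, they do not depend on $\ep$ or $m$.

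The planes and walls of the chain are its {\it faces.} Two faces are {\it remote\/} if their ideal boundaries are at least $c\ep$ apart. Any two distinct walls are remote, and $W_i$ is remote from $Q_j$ for $j\ne i-1,i$. Let $B$ and $B'$ be the closed balls about $o$ of radii $R+D$ and $R+D/2$. For a face $Y$, put $T_Y:=\pi_Y^{-1}(\ov Y\setminus B)$.

\hd{2.4.1. Lemma.} {\sl For a sufficiently large constant $D$, the following holds. Every face $Y$ meets $B'$, and $T_Y$ does not. If $Y,Y'$ are remote, then $T_Y$ is disjoint from $T_{Y'}$ and from $\ov Y'$. The sets $\pi_{W_i}B$ have bounded diameter.}

\hd{Proof.} Here the terms $O(1)$ do not depend on $D$. We have $\dist(o,Y)=-\log\diam\partial Y+O(1)$. So $\dist(o,W_i)=R+O(1)$, and every face meets $B'$. By (A), if $\pi_Yx$ is at distance $\ge\delta$ from $\pi_Yo$, then $[o,x]$ passes near both points. This shows that $\pi_{W_i}B$ lies within $D+O(1)$ of $\pi_{W_i}o$.

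Let $x\in T_Y\cap X$, and let $\zeta\in\partial Y$ be the end of the ray from $\pi_Yo$ through $\pi_Yx$. Both $[o,x]$ and $[o,\zeta)$ pass near $\pi_Yx$. Hence
$$\dist(o,x)\ge(x|\zeta)\ge R+D-O(1),$$
and $x\notin B'$. If also $x\in T_{Y'}\cup Y'$, then $\dist(o,\pi_{Y'}x)\ge R+D-O(1)$, and the same argument gives $\zeta'\in\partial Y'$ with $(x|\zeta')\ge R+D-O(1)$. Then $(\zeta|\zeta')\ge R+D-O(1)$, which is impossible for remote faces and large $D$. As tubes are open, ideal points need no separate treatment\eop

Fix such a $D$ and write $T_i:=T_{W_i}$. Choose a normal subgroup $\Gamma_*\subset\Gamma$ of finite index whose nontrivial elements move every point of $P$ by more than a large constant. Put
$$H_i:=g_i(H\cap\Gamma_*)g_i^{-1},\qquad F_i:=W_i/H_i.$$
Since $z_i$ commutes with $H$ and $\Gamma_*$ is normal, $H_i$ also lies in $g_{i-1}\Gamma_*g_{i-1}^{-1}$. By Lemma 2.4.1, we can choose the constant so that $(W_i\cap B)^+$ embeds into $F_i$ and, for $1\ne h\in H_i$,
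$$h(\ov X\setminus T_i)\subset T_i\setminus B,\qquad\dist\big(W_i\cap B,\,h(W_i\cap B)\big)\ge\delta.\eqno(2)$$
The sets $W_i\cap B$, with trivial groups, are independent cores in $\ov X$. The surgery with the manifolds $F_i$ gives a neat manifold $\ov M(\mathcal H)$, where $\mathcal H=H_1*\dots*H_m$. For $0\le i\le m$, put
$$\Lambda_i:=H_i*H_{i+1}\subset g_i\Gamma_*g_i^{-1},\qquad\Theta_i:=\Lambda_i\big((Q_i\cap B)\cup W_i\cup W_{i+1}\big)\subset Q_i.$$

\hd{2.4.2. Lemma.} {\sl There is a constant $\kappa$ such that, for all $i,j$ and all $h\in\mathcal H$,

{\rm(i)} $\Theta_i$ is $\kappa$-quasiconvex;

{\rm(ii)} $hQ_j\cap Q_i=\varnothing$ unless $h\in\Lambda_i\Lambda_j$;

{\rm(iii)} $\pi_{Q_i}(hQ_j)$ lies within $\kappa$ of $\Theta_i$ unless $j=i$ and $h\in\Lambda_i$.}

\hd{Proof.} Take $x\in Q_i\cap B'$. Every point of $\Theta_i$ is joined to the orbit $\Lambda_ix$ by at most two geodesic segments inside $\Theta_i$. So, for (i), it suffices to consider $[x,\lambda x]$, where $\lambda=h_1\cdots h_r\in\Lambda_i$ is a reduced word. Put $\lambda_t:=h_1\cdots h_t$, and let $h_t\in H_s$. By (2), neither $\lambda_{t-1}^{-1}x$ nor $\lambda_t^{-1}\lambda x$ lies in $T_s$. Hence the projections of $x$ and $\lambda x$ to the wall $\lambda_{t-1}W_s=\lambda_tW_s$ are points
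$$a_t\in\lambda_{t-1}(W_s\cap B),\qquad a'_t\in\lambda_t(W_s\cap B).$$
By (2) and (A), the segment $[x,\lambda x]$ passes within $\delta$ of each of $x,a_1,a'_1,\dots,a_r,a'_r,\lambda x$. Any two consecutive points of this list lie in a convex subset of $\Theta_i$. So the whole segment lies within $\delta$ of $\Theta_i$.

In (ii) and (iii), we may replace $h$ by a shortest element of $\Lambda_ih\Lambda_j$. Suppose that $h\ne1$. Its first letter lies in some $H_s$ with $W_s$ remote from $Q_i$, and its last letter lies in some $H_t$ with $W_t$ remote from $Q_j$. By (2), $hQ_j\subset T_s$. By Lemma 2.4.1, $T_s$ misses $Q_i$ and $\pi_{Q_i}T_s\subset B$.

Now let $h=1$ and $j\ne i$. If $|i-j|\ge2$, then $\pi_{Q_i}Q_j\subset B$ by Lemma 2.4.1. If $|i-j|=1$, take $y\in Q_j$ and let $w$ be its projection to the common wall. The triangle $y,w,\pi_{Q_i}y$, if nondegenerate, has an angle $\ge c$ at $w$ and a right angle at $\pi_{Q_i}y$. This bounds $\dist(w,\pi_{Q_i}y)$\eop

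\hd{2.5. The Book.} Let $K_i$ be the closed $(\kappa+\delta)$-neighbourhood in $Q_i$ of the convex hull of $\Theta_i$. By Lemma 2.4.2 (i), $K_i^+$ lies within a bounded distance of $\Theta_i$. The set $Q_i\cap B$ lies in a ball of $Q_i$ of radius $R+D$, and the $F_i$'s are copies of one compact manifold. So $K_i^+$ is covered by the $\Lambda_i$-orbits of $O(\ep^{1-n})$ unit balls. By Lemma 2.1.1, $C_i:=K_i^+/\Lambda_i$ embeds into a closed manifold $N_i=Q_i/\Gamma_i$, where $\Lambda_i\subset\Gamma_i\subset g_i\Gamma g_i^{-1}$. The isometry $g_i^{-1}$ induces a covering $N_i\to N$ of some degree $d_i$, and
$$d:=d_0+\dots+d_m=O(m\ep^{1-n}).\eqno(3)$$

By (2), an element of $\Lambda_i$ whose reduced word begins in $H_{i+1}$ takes $W_i$ into $T_{i+1}$, and takes $W_{i+1}$ to itself or into $T_{i+1}$. The symmetric statement also holds. So $F_i$ and $F_{i+1}$ are disjoint embedded hypersurfaces in $C_i\subset N_i$. Also by (2), and since $C_i$ is embedded,
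$$\text{no $\Gamma_i$-translate of $W_i$ or $W_{i+1}$, other than these two, meets $B$.}\eqno(4)$$

Fix integers $k\ge1$ and $l\ge0$. Let $\widehat N_0$ be the cyclic cover of $N_0$ of degree $k+l$ dual to $F_1$. It is connected because $F_1$ is nonseparating. It contains $k+l$ disjoint copies of $C_0$ because $\pi_1C_0=H_1$. Take $k$ copies of $N_1\cup_{F_2}N_2\cup\dots\cup_{F_m}N_m$, and attach them along $F_1$ to $k$ different copies of $C_0$ in $\widehat N_0$. The resulting space $\mathcal B$ is the {\it Book.} Near each $F_i$, it consists of four half-spaces with a common boundary. So it is locally CAT($-1$).

\hd{2.5.1. Proposition.} {\sl There are a neat manifold $\ov M(\Pi)$ and a homotopy equivalence $\varphi:\mathcal B\to\ov M(\Pi)$ given on the pieces by the inclusions $Q_i\subset X$. Two distinct points of $\mathcal B$ have the same image exactly when, in one of the $k$ copies, they are the images in $C_i$ and $C_j$ of a point of $Q_i\cap Q_j$ with $|i-j|\ge2$.}

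\hd{Proof.} By Lemma 2.4.2 (iii) and (B), the cores $(Q_i,\Lambda_i,K_i)$ in $\ov M(\mathcal H)$ are independent. Apply the surgery to $k$ copies of $\ov M(\mathcal H)$, using $\widehat N_0$ and $k$ copies of $N_1,\dots,N_m$. The space $C_0\cup_{F_1}C_1\cup\dots\cup_{F_m}C_m$ is aspherical, and its map to $\ov M(\mathcal H)$ is an isomorphism on $\pi_1=H_1*\dots*H_m$. So Lemma 2.3.1 gives the first assertion.

By Lemma 2.4.2 (iii), the images of the $C_i$'s miss the removed tubes. The rest of $\mathcal B$ is the zero section of the glued bundles and has no double points. Lemma 2.4.2 (ii) gives the second assertion\eop

\sect{3. Some Elementary Topology and the Euler Number}

In this section, we find a cover of $N$ inside the Book and identify the corresponding hyperbolic manifold.

\smallskip

Cut $\mathcal B$ along all the hypersurfaces $F_i$ at which it was glued, and glue the four sides back in two pairs. The negative side in $N_{i-1}$ is glued to the positive side in $N_i$, and the positive side in $N_{i-1}$ to the negative side in $N_i$. (For $i=1$, read $\widehat N_0$ in place of $N_0$.) We get a closed hyperbolic manifold $N'$ with a map to $\mathcal B$. The coverings $N_i\to N$ agree on the $F_i$'s and respect their sides. So they define a covering $p:N'\to N$ with
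$$\deg p=kd+ld_0.$$

The manifold $N'$ is connected. Indeed, $N_m\setminus F_m$ is connected. For $0<i<m$, every component of $N_i\setminus(F_i\cup F_{i+1})$ is adjacent to $F_{i+1}$, since $F_i$ does not separate. By descending induction, each of the $k$ copies gives a connected manifold with two boundary components. The pieces of $\widehat N_0$ join these in a cycle.

\hd{3.1. Lemma.} {\sl The group $\Pi':=\pi_1N'$ is a convex cocompact subgroup of $\Pi$, and $\ov M:=\ov M(\Pi')$ is neat.}

\hd{Proof.} The map $N'\to\mathcal B$ is a local isometry. So the universal cover $\widetilde N'$ is a convex subset of $\widetilde{\mathcal B}$, and $\Pi'$ is a quasiconvex subgroup of $\Pi$. By [BM], the limit set of $\Pi$ has topological dimension $\mathrm{cd}\,\Pi-1=n-1$. A closed set of this dimension is nowhere dense and separates no connected open subset of $\partial X=S^{2n-1}$. Hence $\Omega_{\Pi'}$ is connected, and every loop in it is homotopic in $\Omega_{\Pi'}$ to a loop in the simply connected set $\Omega_\Pi\subset\Omega_{\Pi'}$\eop

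Let $f:N'\to\ov M$ be the homotopy equivalence obtained by lifting $\varphi$. Let $\nu_0$ be the normal bundle of $N$ in $X/\Gamma$. It is trivial in the real case and isomorphic to $TN$, up to orientation, in the complex case.

\hd{3.2. Proposition.} {\sl The bundle $f^*T\ov M$ is isomorphic to $p^*(TN\oplus\nu_0)$. In the complex case, it is isomorphic to $TN'\otimes\mathbb C$ as a complex bundle. The self-intersection number of $f_*[N']$ equals $e(\nu_0)\deg p+2kI$.}

\hd{Proof.} First we find the double points of $f$. The space $\widetilde{\mathcal B}$ is a tree of planes glued along walls. Call the $\Pi$-translates of $\widetilde N'$ {\it leaves.} Each component of the complement of the walls lies in exactly one leaf, and a leaf meets a plane in the closure of at most one such component. The double points of $f$ correspond to the $\Pi$-orbits of pairs formed by a leaf and two of its points with the same image in $X$.

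By Proposition 2.5.1, such points come, in one of the $k$ copies, from a point of $Q_i\cap Q_j$ with $j\ge i+2$. This point lies in $B$ by Lemma 2.4.1. A leaf through both points contains a path in $Q_{i+1}$ from $W_{i+1}$ to $W_{i+2}$. So it is the leaf through the positive side of $W_{i+1}$ in $Q_{i+1}$. By (4) and the gluing rule, this leaf meets every $Q_t\cap B$ exactly in $S_t\cap B$. Hence the double points of $f$ are $k$ copies of those of the bent plane, with the same local numbers.

The lift of $f$ is obtained from the inclusion $P\subset X$ by bending along disjoint walls, with parameters $z_i^{\pm1}$. Since $Z$ commutes with $H$, arbitrary values of the $z_i$'s define a representation of $\pi_1N'$ and an equivariant map $P\to X$ [JM]. If no $z_i$ takes $P^+$ to $P^-$, we can round the corners in the directions normal to the walls. This gives an equivariant immersion that depends continuously on the $z_i$'s. The set $\{z\in Z\mid zP^+\ne P^-\}$ is connected, so we can move all the $z_i$'s to $1$ within it. This proves the assertions on $f^*T\ov M$. It also shows that the rounded $f$ has oriented normal bundle $p^*\nu_0$.

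For even $n$, the self-intersection number of an immersion is the Euler number of its normal bundle plus twice the algebraic number of its double points\eop

\hd{3.3. Proposition.} {\sl The manifold $\ov M$ is diffeomorphic to the closed disc bundle of an oriented vector bundle $\nu$ of rank $n$ over $N'$. This bundle is stably isomorphic to $p^*\nu_0$, and $e(\nu)=e(\nu_0)\deg p+2kI$.}

\hd{Proof.} For $n\ge3$, a map from a closed connected $n$-manifold to a connected $2n$-manifold that is surjective on $\pi_1$ is homotopic to a smooth embedding [Hae]. Apply this to $f$. Let $\nu$ be the normal bundle of the embedding, and let $U$ be the complement in $\ov M$ of an open tubular neighbourhood.

Since $n\ge3$ and $\ov M$ is neat, the inclusions of both boundary components into $U$ are isomorphisms on $\pi_1$. By excision in the universal cover, the inclusion of the inner component is a homotopy equivalence. By duality, so is that of the outer one. Thus $U$ is an $h$-cobordism of dimension $2n\ge6$. The Whitehead group of the fundamental group of a closed real hyperbolic manifold vanishes [FJ], so $U$ is a product by the $s$-cobordism theorem. The rest follows from Proposition 3.2\eop

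\hd{3.4. Lemma.} {\sl Let $N$ be admissible of dimension $n\ge3$. A vector bundle over $N$ with vanishing rational Pontryagin classes is stably trivial over some finite cover. Suppose that $N$ is oriented and that $\xi$ is an oriented stably trivial bundle of rank $n$. If $n$ is even, $\xi$ is determined by its Euler number. If $n$ is odd, $\xi$ is trivial over every connected cover of even degree.}

\hd{Proof.} The group $\pi_1N$ is good in the sense of Serre [MZ]. So, on $N$ and on its finite covers, every cohomology class of positive degree with finite coefficients dies in a further finite cover. The same holds for integral torsion classes of degree $\ge2$, as they are Bocksteins. The successive obstructions to stable triviality have coefficients in $\pi_i\mathrm{BO}$. This group is finite unless $i=4j$. For $i=4j$, a nonzero multiple of the obstruction is the $j$th Pontryagin class, so the obstruction is torsion. We can therefore kill the obstructions one at a time.

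If $\xi$ is stably trivial of rank $n$, then $\xi\oplus\mathbb R$ is trivial. So $\xi$ is the pullback of $TS^n$ by a map $N\to S^n$, which is determined up to homotopy by its degree. For even $n$, the Euler number is twice this degree. For odd $n$, the class of $TS^n$ in $\pi_n\mathrm{BSO}(n)$ has order at most $2$\eop

\hd{Proof of Theorem 1.1.} The Pontryagin forms of a real hyperbolic metric vanish. Those of a complex hyperbolic metric are constant multiples of powers of the K\"ahler form. Rational cohomology injects into that of a finite cover. So each of (b) and (c) implies (a).

Assume (a). By Lemma 3.4, we may suppose that $N$ is as in Subsection 2.1 and that $\xi$ and $TN$ are oriented and stably trivial. Then $\nu_0$ is stably trivial too. If $n$ is odd, both $\xi$ and $\nu_0$ are trivial over the double cover dual to $F$, and the corresponding double cover of $X/\Gamma$ is the required manifold.

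Let $n$ be even and put $a:=e(\xi)-e(\nu_0)$. If $a=0$, then $\xi\simeq\nu_0$ and we take $X/\Gamma$. Otherwise, take a chain from Proposition 2.2.1 whose index has the sign of $a$. By (3), $d=O(\ep^{1-2n})$, while $|I|\ge c\ep^{-2n}$. So $2|I|\ge|a|d$ for small $\ep$. Put
$$k:=|a|d_0,\qquad l:=2|I|-|a|d.$$
Then $\deg p=2|I|d_0$ and $2kI=a\deg p$. By Proposition 3.3, $\nu$ is stably trivial and $e(\nu)=e(\xi)\deg p$. By Lemma 3.4, $\nu\simeq p^*\xi$.

In every complex case above, the tangent bundle restricts on the base to the complexification of a real bundle. So the first real Chern class vanishes, and the K\"ahler form is exact\eop

\hd{Proof of Corollary 1.2.} Pass to a cover as in Subsection 2.1. Passing further to a cyclic cover dual to $F$, we make $q\chi$ an even integer. Apply Theorem 1.1 to the pullback of $TS^n$ by a map of degree $q\chi/2$, and to the trivial bundle\eop

\hd{3.5. Remark.} The passage to a cover is necessary, even for variable curvature. Let $N$ be oriented and admissible of even dimension $n\ge4$, and let $b\ge1$. By [Bel2], only finitely many bundles of rank $n$ over $N$ have a complete metric with curvature in $[-b,-1]$. So all but finitely many pullbacks of $TS^n$ have no such metric, although each has a finite cover of constant curvature $-1$.

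\hd{3.6. Remark.} For $n=2$, the ideal boundary of a plane has codimension $2$, so Lemma 2.3.1 fails. Also, double points cannot be removed as in Proposition 3.3.

\hd{3.7. Remark.} The boundary of the disc bundle in Theorem 1.1 is $\Omega_{\Pi'}/\Pi'$. So, under condition (a), the sphere bundle of $\xi$ has a finite cover with a uniformizable flat conformal structure, and one with a uniformizable spherical CR structure.

\sect{4. Existence of the Chain: Some Lie Theory}

In this section, we show that bending can reach any element of $G$ exactly while avoiding countably many given planes.

\hd{4.1. Lemma.} {\sl Let $U\subset\ov P$ be an open half-space whose frontier contains $x\in P$. For either sign, some $\gamma\in\Gamma$ satisfies $\gamma P^\pm\subset U$ and $\dist(\gamma o,x)=O(1)$. The constant depends only on $\Gamma$.}

\hd{Proof.} The inclusion holds for a high power of an element with attracting point in $U$ and repelling point outside $P^\pm$. It is an open condition on $(x,U)$, and $\Gamma$ acts cocompactly on such pairs\eop

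A {\it word\/} is an expression $z_1\gamma_2z_2\cdots\gamma_rz_r$ with $z_j\in Z$ and $\gamma_j\in\Gamma^+$. Fixing the $\gamma_j$'s, we obtain a map $\Phi:Z^r\to G$. The word is {\it regular\/} if $\Phi$ is a submersion at $(z_1,\dots,z_r)$. The values of all words form a semigroup $\mathcal S$ that contains $Z$ and $\Gamma^+$.

\hd{4.2. Lemma.} {\sl Regular words exist, and $\mathcal S=G$.}

\hd{Proof.} We first show that the closure $\ov{\mathcal S}$ is a group, by the argument for syndetic semigroups in [GH]. By Lemma 4.1, every point of $P^+\cap P$ is within a bounded distance of $\Gamma^+o$. Some element of $Z$ interchanges $P^+$ and $P^-$. So the stabilizer $L'$ of $P$ in $G$ equals $(\mathcal S\cap L')A$ for a compact set $A\subset L'$. Given $\gamma\in\Gamma^+$, choose inductively $a_j\in A$ and $s_j\in\mathcal S$ with $\gamma^{-1}a_j=s_{j+1}a_{j+1}$. For $i<j$,
$$\gamma^{-1}a_ia_j^{-1}=s_{i+1}\gamma s_{i+2}\cdots\gamma s_j\in\mathcal S.$$
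By compactness, $a_ia_j^{-1}$ can be arbitrarily close to $1$. So $\gamma^{-1}\in\ov{\mathcal S}$, and $\ov{\mathcal S}$ is a group.

Next, $\Gamma^+$ generates $\Gamma$. Indeed, fix $\alpha\in\Gamma^+$; its attracting point lies outside $P^-$. Given $\gamma\in\Gamma$, Lemma 4.1 provides $\beta\in\Gamma^+$ such that $\gamma\beta P^+$ misses the repelling point of $\alpha$. Then $\alpha^j\gamma\beta\in\Gamma^+$ for large $j$.

The Lie algebra of $\ov{\mathcal S}$ thus contains the Lie algebra $\mathfrak z$ of $Z$ and is invariant under $Z$ and $\Gamma$. By Borel's density theorem, it is invariant under $L$. The groups $Z$ and $\mathrm{SO}(n)\subset L$ together move $T_oP$ to a spanning set of $T_oX$, so $Z$ and $L$ generate $G$. As the Lie algebra $\mathfrak g$ of $G$ is simple, $\ov{\mathcal S}=G$.

The image of $d\Phi$, translated to $1$ on the right, is the sum of the spaces $\Ad(z_1\gamma_2\cdots z_j)\mathfrak z$. If this sum is not $\mathfrak g$, the density of $\mathcal S$ allows us to enlarge it by prolonging the word. So regular words exist, and $\mathcal S$ contains a nonempty open set $V$. For every $g\in G$, the open set $gV^{-1}$ meets $\mathcal S$. Hence $g\in\mathcal S$\eop

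\hd{4.3. Lemma.} {\sl Let $Q$ be a plane. For almost every $z\in Z$, the set $z(\partial P\setminus\partial W)$ misses $\partial Q$.}

\hd{Proof.} In the real case, send a point of $\partial X\setminus\partial W$ to the direction of its component orthogonal to $W$. This is a smooth map to $S^n$, and $z(\partial P\setminus\partial W)$ is the preimage of $\pm z(1,0,\dots,0)$. The image of $\partial Q\setminus\partial W$ has measure zero, since $\dim\partial Q=n-1$.

In the complex case, the union of the sets $z(\partial P\setminus\partial W)$ is
$$\Sigma:=\{x\in\partial X\mid x_1\ne0,\ x_2,\dots,x_n\in\mathbb R\}.$$
The contact form $\mathrm{Im}\sum\ov x_jdx_j$ equals $|x_1|^2d\arg x_1$ on $\Sigma$. It vanishes on $\partial P$, and hence on $\partial Q$, since $G$ preserves its kernel. The semialgebraic set $\Sigma\cap\partial Q$ is a finite union of connected submanifolds. So $\arg x_1$ takes only finitely many values on it\eop

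The planes of a word are $Q_0:=P$ and $Q_j:=z_1\gamma_2\cdots z_jP$. Those with $0<j<r$ are {\it inner.} Its walls are $W_j:=z_1\gamma_2\cdots z_jW$.

\hd{4.4. Proposition.} {\sl Let $h\in G$ satisfy $\partial W\cap h\partial W=\varnothing$. Let $\mathcal O$ be a countable union of ideal boundaries of planes that contains $\partial P$ and $h\partial P$. Then $h$ is the value of a regular word with the following properties.

{\rm(i)} Consecutive planes are distinct.

{\rm(ii)} Nonconsecutive inner planes have disjoint ideal boundaries.

{\rm(iii)} For an inner plane, $\partial Q_j\cap\mathcal O$ is $\partial W$ if $j=1$, is $h\partial W$ if $j=r-1$, and is empty otherwise.}

\hd{Proof.} First let $z_1,z_2,\dots$ vary freely. By Lemma 4.3 and Fubini's theorem, for almost all values, $\partial Q_j\setminus\partial W_j$ misses $\mathcal O$ and the ideal boundaries of all preceding planes. For $j\ge2$, we have $\partial W_j\subset\partial Q_{j-1}\setminus\partial W_{j-1}$, since $\gamma_j\in\Gamma^+$. So, for almost all values, consecutive planes are distinct, $\partial Q_1\cap\mathcal O=\partial W$, and $\partial Q_j$ misses $\mathcal O\cup\partial Q_0\cup\dots\cup\partial Q_{j-2}$ for $j\ge2$. Call this the {\it forward\/} statement. The symmetric {\it backward\/} statement holds for the planes $hz_r^{-1}P$, $hz_r^{-1}\gamma_r^{-1}z_{r-1}^{-1}P,\dots$, with $h\partial W$ in place of $\partial W$.

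By Lemma 4.2, $h$ is the value of a word $w\gamma w\gamma w\gamma w'$ with $w$ regular. The variables of the three copies of $w$ form three {\it blocks,} each of at least two variables. Near this word, $\Phi^{-1}(h)$ is a manifold consisting of regular words. Its projection to the variables outside any one block is a submersion, so the preimages of null sets are null. It suffices to check that each single condition holds almost everywhere on this manifold.

A condition concerns two planes $Q_i,Q_j$ with $i<j$, or one plane, in which case we put $i=j$. Divide the variables into three groups:
$$z_1,\dots,z_i;\qquad z_{i+1},\dots,z_j;\qquad z_{j+1},\dots,z_r.$$
One of the blocks lies entirely in one group. If this is the third group, apply the forward statement. If it is the first, apply the backward one. If it is the second, then $j\ge i+2$, and the first and third groups vary independently. By the forward statement, $\partial Q_i$ almost always meets $\mathcal O$ only within $\partial W$, and so misses $h\partial W$. The backward statement for $\mathcal O\cup\partial Q_i$ then shows that $\partial Q_j$ almost always misses $\partial Q_i$\eop

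\sect{5. Existence of the Chain: Sheets and Necks}

In this section, we arrange the two families of planes, join them, and prove Proposition 2.2.1. Constants depend only on $X$ and $\Gamma$. Put $\tau:=\ep^{-1/(n+2)}$ and, as before, $R:=\log(1/\ep)$.

\hd{5.1. Lemma.} {\sl There are $a,b>0$ such that, for all small $\ep$, there exist planes $P_0,\dots,P_s$, called {\it sheets,} and points $p_i\in\partial P_{i-1}$, $q_i\in\partial P_i$, $1\le i\le s$, with the following properties. All sheets pass within distance $1$ of $o$, and, for $i\ne j$,
$$\varrho(\partial P_i,\partial P_j)\ge a\ep,\qquad\varrho(p_i,q_i)\le\ep/a,\qquad\varrho(p_i,p_j)\ge\tau\ep.$$
For $t\ge1$, a $\varrho$-ball of radius $t\ep$ meets $O(t^n)$ of the $\partial P_i$'s. All sheets but one form two families of $\lfloor b/\ep\rfloor^n$ disjoint planes. For suitable orientations, any two planes from different families cross within distance $1$ of $o$, always with the same prescribed sign.}

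\hd{Proof.} Let $J\in G$ be the multiplication by $\sqrt{-1}$ in $\mathbb C^n$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis. For $v\in P$, consider the planes
$$A_v:=X\cap\pi_{JP}^{-1}(Jv),\qquad A'_v:=X\cap\pi_P^{-1}(v).$$
The planes $A_0=P$ and $A'_0=JP$ cross transversally at $o$. Choose $b$ so small that, for $v,v'\in[0,b]^n$, the planes $A_v$ and $A'_{v'}$ still cross transversally within distance $1$ of $o$ and have ideal boundaries a definite distance apart. Orient each family continuously. Then all crossings have the same sign, which we can prescribe.

Let $v$ run over the grid $\ep\{1,\dots,\lfloor b/\ep\rfloor\}^n$. Order the grid so that consecutive points are adjacent and the last one is $v_0:=(\ep,\dots,\ep)$. The sheets are the $A_v$'s in this order, then the plane $E$ spanned by $\mathbf e_1,\mathbf e_2,J\mathbf e_3,\dots,J\mathbf e_n$, and then the $A'_v$'s in the reverse order.

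The projection $\pi_P$ is smooth on $\ov X\setminus\partial P$. In the real case, it is linear. In the complex case, it takes a representative $x\in\mathbb C^{n,1}$ with $\langle x,\ov x\rangle<0$ to its real part. By (1), $\varrho(\zeta,\eta)\ge|\zeta-\eta|/2$. Hence $\varrho(\partial A'_v,\partial A'_{v'})$ is at least a constant times $|v-v'|$. The plane $E$ is invariant under the reflection in $P$. So $\pi_P\ov E\subset\ov E\cap\ov P$, and this coordinate subspace is at Euclidean distance $\ge\ep$ from the grid. The same arguments apply to $JP$. This proves the first inequality and the bound $O(t^n)$.

Let $|v-v'|=O(\ep)$, and let $\ell$ be the geodesic from $Jv$ to $Jv'$. The transvection along $\ell$ takes $A_v$ to $A_{v'}$. Let $w$ be a unit vector tangent to $A_v$ at $Jv$; in the complex case, we require it to be orthogonal to the complex line of $\ell$. Then $w$ and $\ell$ are tangent to a totally geodesic surface of curvature $-1$. In this surface, one sees that the transvection moves the end of the ray directed by $w$ by $O(\ep)$ in the metric $\varrho$. These ends form a connected subset of $\partial A_v$, of diameter bounded below, all of whose points are $O(\ep)$-close to $\partial A_{v'}$. The same holds in the second family.

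Applied to $0$ and $v_0$, this shows that the points $(\mathbf e_1-\mathbf e_2)/\sqrt2$ and $J(\mathbf e_3-\mathbf e_4)/\sqrt2$ of $\partial E$ are $O(\ep)$-close to $\partial A_{v_0}$ and $\partial A'_{v_0}$, respectively. This gives the two pairs $p_i,q_i$ that involve $E$. Choose the other $p_i$'s one at a time in the connected sets above. Each sheet carries at most one $p_j$, so only $O(\tau^n)$ earlier points lie within $\tau\ep$ of $\partial P_{i-1}$. The balls of radius $\tau\ep$ about them have total diameter $O(\tau^{n+1}\ep)$, which tends to $0$. So they do not cover the connected set, and we can choose $p_i$ outside them\eop

For each sheet, choose $f_i\in G$ taking $P$ to $P_i$ with its orientation. For $p\in\partial P_i$, let $x(p)$ be the point at distance $R$ along the ray from $\pi_{P_i}o$ to $p$. Let $U(p)\subset\ov P_i$ be the open half-space containing $p$ whose frontier is orthogonal to this ray at $x(p)$. Its ideal boundary has diameter $O(\ep)$. By Lemma 4.1, there are $u_i\in f_{i-1}\Gamma$ and $u'_i\in f_i\Gamma$ with
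$$u_iP^+\subset U(p_i),\quad u'_iP^-\subset U(q_i),\quad\dist\big(u_io,x(p_i)\big)=O(1),\quad\dist\big(u'_io,x(q_i)\big)=O(1).$$
As $\tau\to\infty$, the half-spaces $U(q_i)$ and $U(p_{i+1})$ are disjoint for small $\ep$. So ${u'_i}^{-1}u_{i+1}\in\Gamma^+$.

An $i$th {\it neck\/} is a word with value $h_i:=u_i^{-1}u'_i$. We move its planes and walls by $u_i$, so that it leads from $P_{i-1}$ to $P_i$. If we choose a neck for every $i$, the sheets and the inner planes of the necks form a chain. (It starts with $g_0:=u_1\gamma^{-1}$ for any $\gamma\in\Gamma^+$.) The slab in the sheet $P_i$ contains the complement of $U(q_i)\cup U(p_{i+1})$.

\hd{5.2. Lemma.} {\sl There is $c>0$ such that, for all small $\ep$ and every $i$, some $i$th neck has the following properties. It has at most $1/c$ planes. The ideal boundaries of its inner planes lie within $\ep/c$ of $p_i$. The conditions for a $(c,\ep)$-chain hold for its walls and angles, and for every nonconsecutive pair formed by one of its inner planes and either another one or a sheet.}

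\hd{Proof.} Suppose not. Then there is a sequence $\ep\to0$, with indices $i=i(\ep)$, for which no neck has these properties with some $c=c(\ep)\to0$. We pass to subsequences freely. Move the whole picture by $u_i^{-1}$, so that $P_{i-1}$ and $P_i$ become $P$ and $h_iP$. Since $\dist\big(x(p_i),x(q_i)\big)=O(1)$, we may assume that $h_i\to h\in G$.

We have $\dist(o,u_i^{-1}o)=R+O(1)$. So, representing $u_i^{-1}o$ by a vector of norm $-1$, we may assume that $\omega_\ep:=\ep u_i^{-1}o$ converges to a nonzero isotropic vector $\omega$. It represents a point of $\partial P$, since $P_{i-1}$ passes near $o$. By (1), the metric $\varrho/\ep$ becomes $\varrho_\ep$, where
$$\varrho_\ep(\zeta,\eta)^2=\frac{|\langle\zeta,\eta\rangle|}{2|\langle\zeta,\omega_\ep\rangle\langle\omega_\ep,\eta\rangle|}.$$
Let $\zeta_\ep\to\zeta\ne\omega$ and $\eta_\ep\to\eta$. The formula shows that
$$\varrho_\ep(\zeta_\ep,\eta_\ep)\to0\iff\eta=\zeta,\qquad\varrho_\ep(\zeta_\ep,\eta_\ep)\to\infty\iff\eta=\omega.\eqno(5)$$
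The spheres $\partial W$ and $h_i\partial W$ have bounded $\varrho_\ep$-diameter. By (5), $\omega\notin\partial W\cup h\partial W$.

Distinct sheets are $a$-separated in $\varrho_\ep$. By (5), points on two distinct sheets cannot converge to a common point other than $\omega$. In particular, $\partial W\cap h\partial W=\varnothing$. Moreover, no point of $\partial W$ is a limit of points on sheets other than $P$, and no point of $h\partial W$ is a limit of points on sheets other than $h_iP$. Each compact subset of $\partial X\setminus\{\omega\}$ meets boundedly many sheets, and a limit of ideal boundaries of planes is such a boundary or a point. So, along a diagonal subsequence, all limit points of the ideal boundaries of the sheets lie in a countable union $\mathcal O$ of ideal boundaries of planes.

Apply Proposition 4.4 to $h$ and $\mathcal O$. The ideal boundary of each inner plane of the resulting word misses $\omega$. It also contains no limit of points on the sheets not consecutive to that plane. Since the word is regular, $h_i$ is the value of a word with the same $\gamma_j$'s and with $z_j$'s that converge to the given ones. By the formula for $\varrho_\ep$ and by (5), these words have all the required properties with a fixed $c>0$. This is a contradiction\eop

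\hd{Proof of Proposition 2.2.1.} Choose the necks by Lemma 5.2. Inner planes of different necks have ideal boundaries at least $(\tau-2/c)\ep$ apart. So, after decreasing $c$, we have a $(c,\ep)$-chain of length $O(\ep^{-n})$ for all small $\ep$.

The crossings of the two families lie in the interiors of the slabs. They contribute $\pm\lfloor b/\ep\rfloor^{2n}$ to the index, with the prescribed sign. Every other double point involves $E$ or an inner plane of a neck. The plane $E$ is involved in $O(\ep^{-n})$ of them.

Let an inner plane $Q$ of the $i$th neck meet another plane $Q'$ of the chain at $x$. Since $\diam\partial Q=O(\ep)$, we have $\dist(o,x)\ge R-O(1)$. Every geodesic through $x$ has an end $\zeta$ with $(x|\zeta)\ge R-O(1)$. Taking one such geodesic in $Q$ and one in $Q'$, we see that $\partial Q'$ comes within $O(\ep)$ of $p_i$. Only $O(1)$ sheets do so, and, for small $\ep$, no inner plane of another neck does. Hence the necks are involved in $O(\ep^{-n})$ double points. All local numbers are bounded, so
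$$I=\pm\lfloor b/\ep\rfloor^{2n}+O(\ep^{-n}).$$
It remains to decrease $c$ once more\eop

\sect{6. References}

[AG] S.~Anan$'$in, N.~Gusevskii, {\it Complex hyperbolic structures on disc bundles over surfaces. {\rm II.} Example of a trivial bundle,} arXiv preprint, December 2005

[AGG] S.~Anan$'$in, C.~H.~Grossi, N.~Gusevskii, {\it Complex hyperbolic structures on disc bundles over surfaces,} Int.~Math.~Res.~Not.~(2011), No.~19, 4295--4375

[And] M.~T.~Anderson, {\it Metrics of negative curvature on vector bundles,} Proc.~Amer.~Math.~Soc.~{\bf99} (1987), 357--363

[Bel1] I.~Belegradek, {\it Intersections in hyperbolic manifolds,} Geom.~Topol.~{\bf2} (1998), 117--144

[Bel2] I.~Belegradek, {\it Pinching, Pontrjagin classes, and negatively curved vector bundles,} Invent.~Math.~{\bf144} (2001), 353--379

[BH] M.~R.~Bridson, A.~Haefliger, {\it Metric Spaces of Non-Positive Curvature,} Springer, 1999

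[BHP] K.~Bou-Rabee, M.~F.~Hagen, P.~Patel, {\it Residual finiteness growths of virtually special groups,} Math.~Z.~{\bf279} (2015), 297--310

[BM] M.~Bestvina, G.~Mess, {\it The boundary of negatively curved groups,} J.~Amer.~Math.~Soc.~{\bf4} (1991), 469--481

[Bou] M.~Bourdon, {\it Structure conforme au bord et flot g\'eod\'esique d'un {\rm CAT($-1$)}-espace,} Enseign.~Math.~{\bf41} (1995), 63--102

[Buc] G.~Buck, {\it Four-thirds power law for knots and links,} Nature {\bf392} (1998), 238--239

[CKS] J.~Cantarella, R.~B.~Kusner, J.~M.~Sullivan, {\it Tight knot values deviate from linear relations,} Nature {\bf392} (1998), 237--238

[FJ] F.~T.~Farrell, L.~E.~Jones, {\it $K$-theory and dynamics. {\rm I},} Ann.~of Math.~{\bf124} (1986), 531--569

[GH] W.~H.~Gottschalk, G.~A.~Hedlund, {\it Topological Dynamics,} Amer.~Math.~Soc.~Colloq.~Publ.~{\bf36}, 1955

[GKL] W.~M.~Goldman, M.~Kapovich, B.~Leeb, {\it Complex hyperbolic manifolds homotopy equivalent to a Riemann surface,} Comm.~Anal.~Geom.~{\bf9} (2001), 61--95

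[GLT] M.~Gromov, H.~B.~Lawson Jr., W.~Thurston, {\it Hyperbolic $4$-manifolds and conformally flat $3$-manifolds,} Publ.~Math.~IH\'ES {\bf68} (1988), 27--45

[Hae] A.~Haefliger, {\it Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es,} Comment.~Math.~Helv.~{\bf36} (1961), 47--82

[Hag] F.~Haglund, {\it Finite index subgroups of graph products,} Geom.~Dedicata {\bf135} (2008), 167--209

[HP] M.~F.~Hagen, P.~Patel, {\it Quantifying separability in virtually special groups,} Pacific J.~Math.~{\bf284} (2016), 103--120

[HW1] F.~Haglund, D.~T.~Wise, {\it Special cube complexes,} Geom.~Funct.~Anal.~{\bf17} (2008), 1551--1620

[HW2] F.~Haglund, D.~T.~Wise, {\it A combination theorem for special cube complexes,} Ann.~of Math.~{\bf176} (2012), 1427--1482

[JM] D.~Johnson, J.~J.~Millson, {\it Deformation spaces associated to compact hyperbolic manifolds,} in Discrete Groups in Geometry and Analysis, Progr.~Math.~{\bf67}, Birkh\"auser, 1987, 48--106

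[Kap] M.~Kapovich, {\it Kleinian groups in higher dimensions,} in Geometry and Dynamics of Groups and Spaces, Progr.~Math.~{\bf265}, Birkh\"auser, 2008, 487--564

[Kui] N.~H.~Kuiper, {\it Hyperbolic $4$-manifolds and tesselations,} Publ.~Math.~IH\'ES {\bf68} (1988), 47--76

[Mas] B.~Maskit, {\it Kleinian Groups,} Springer, 1988

[MZ] A.~Minasyan, P.~Zalesskii, {\it Virtually compact special hyperbolic groups are conjugacy separable,} Comment.~Math.~Helv.~{\bf91} (2016), 609--627

\end{document}
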